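\documentclass[12pt]{article}
\usepackage{fullpage,amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{constr}{Construction}
\newtheorem*{example}{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}

\title{Steiner Systems in Quasirandom Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For all $q>r\ge 2$, we determine which notions of quasirandomness, imposed on a $q$-uniform hypergraph and on the links of its sets of at most $r$ vertices, force a Steiner system $S(r,q,n)$ at every positive density. For triple systems the result reads roughly as follows. Fix $p>0$, let $n\equiv 1,3 \pmod 6$ be large, and let $H$ be a $3$-uniform hypergraph on $n$ vertices such that
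\begin{itemize}
  \item for any three digraphs on $V(H)$, at least a $p$ fraction, up to $o(n^3)$, of the triples $(x,y,z)$ with $xy$ in the first, $xz$ in the second and $yz$ in the third span edges of $H$,
  \item in every vertex link, any two sets $X,Y$ are joined by at least $p|X||Y|-o(n^2)$ edges,
  \item every pair of vertices lies in at least $pn$ edges.
\end{itemize}
Then $H$ contains a Steiner triple system on all of its vertices. No regularity of degrees is assumed, and the general theorem allows $p$ to be polynomially small in $n$. None of the three conditions can be omitted in general. Without the first, the threshold for the density of the vertex links is exactly $1/2$, and the same threshold holds for $S(r,r+1,n)$ for every $r$.
\end{abstract}

\section{Introduction}

By a \emph{$k$-graph} on $V$ we mean a family of $k$-subsets of $V$, called edges. Throughout, $|V|=n$. The \emph{link} of a set $S\subseteq V$ in a $k$-graph $H$ is $L_H(S)=\{B\setminus S: S\subseteq B\in H\}$, regarded as a $(k-|S|)$-graph on $V$. In particular $L_H(\emptyset)=H$. We write $d_H(S)=|L_H(S)|$, and $\Delta(H)$ for the largest value of $d_H(S)$ with $|S|=k-1$.

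Let $q>r\geq 1$. A family of $q$-sets \emph{decomposes} an $r$-graph $G$ if the sets $\binom Br$, with $B$ in the family, partition $G$. This is only possible if $G$ is \emph{divisible}, that is, $\binom{q-|S|}{r-|S|}$ divides $d_G(S)$ whenever $|S|<r$. A \emph{Steiner system} $S(r,q,n)$ is a $q$-graph on $V$ which decomposes $\binom Vr$, and $n$ is \emph{admissible} if $\binom Vr$ is divisible. Keevash~\cite{K1} proved that Steiner systems exist for all large admissible $n$. Other proofs appear in~\cite{DP,GKLO,K3}.

An $S(1,q,n)$ is a perfect matching, so each question about perfect matchings has a counterpart for Steiner systems. Lee~\cite{Lee} asked for the counterpart of Dirac's theorem, and proved that minimum codegree $0.88n$ forces a Steiner triple system in a $3$-graph of large admissible order. Zheng~\cite{Zheng} lowered the constant, Delcourt, Lesgourgues and Postle~\cite{DLP} reached the optimal value $3/4$, and Zhang and Ge~\cite{ZG} found the exact threshold.

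For perfect matchings, large degrees are not needed if the edges are well distributed. Lenz and Mubayi~\cite{LM1,LM2} showed that a one-sided quasirandomness condition of any positive density, with minimum degree $\Omega(n^{q-1})$, forces a perfect matching. More generally, they obtained perfect packings from such conditions on a hypergraph and its vertex links. Related results are known for Hamilton cycles~\cite{APS,LMM} and for sparse hypergraphs~\cite{HHM}. All of these concern structures which cover the vertices. Which quasirandomness conditions force a Steiner system with $r\ge2$ appears to have been open even for triple systems. The general theorems in~\cite{GKLO,K1,K2} do allow the blocks to be drawn from a prescribed family. However, they assume an almost regular weighting or subfamily of the blocks, as well as large common neighborhoods. One-sided quasirandomness permits very unequal codegrees, and it permits two pairs to have no common neighbor.

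This paper answers the question for all $q>r\ge 2$. We first define the conditions that we compare.

\subsection{Notions of Quasirandomness}

We use the uniform density conditions of Reiher, R\"odl and Schacht~\cite{RRS}. They are ordered versions of the one-sided discrepancy conditions in~\cite{LM2}, from which we take the word layout.

\begin{definition}
Let $\cI$ be a nonempty family of subsets of $[k]$. An \emph{$\cI$-layout} is a tuple $\Lambda=(\lambda_I)_{I\in\cI}$ with $\lambda_I\subseteq V^I$. Put
\[ K(\Lambda)=\{x\in V^k : (x_i)_{i\in I}\in\lambda_I \text{ for all } I\in\cI\}. \]
A $k$-graph $L$ on $V$ is \emph{$(p,\mu,\cI)$-dense} if every $\cI$-layout $\Lambda$ satisfies
\[ \big|\{x\in K(\Lambda): \{x_1,\dots,x_k\}\in L\}\big|\ \ge\ p|K(\Lambda)|-\mu n^k. \]
When $\cI=\binom{[k]}{j}$, we say \emph{$j$-layout} and \emph{$(p,\mu,j)$-dense}.
\end{definition}

\begin{example}
A $k$-graph $L$ is $(p,\mu,0)$-dense when $k!|L|\ge(p-\mu)n^k$. It is $(p,\mu,1)$-dense when each product $X_1\times\dots\times X_k$ contains at least $p\prod|X_i|-\mu n^k$ ordered edges.
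\end{example}

\begin{definition}
The family $\cI$ has \emph{order at least $j$} if every subset of $[k]$ with at most $j$ elements lies in a member of $\cI$.
\end{definition}

We will often use the following remark. If $\cI$ has order at least $j$, then any subset of $V^k$ defined by a conjunction of conditions, each involving at most $j$ coordinates, equals $K(\Lambda)$ for some $\cI$-layout $\Lambda$.

\subsection{Our Results}

Our main theorem places one condition on the link of each set of at most $r$ vertices.

\begin{thm}\label{thm:main}
For all $q>r\ge2$ there are $c,C>0$ and $n_0$ with the following property. Let $n\ge n_0$ be admissible, let $n^{-c}\le p\le 1/2$, and let $H$ be a $q$-graph on $n$ vertices. If $L_H(S)$ is $(p,p^C,r-|S|)$-dense for every set $S$ with $0\le|S|\le r$, then $H$ contains an $S(r,q,n)$.
\end{thm}

Some special cases illustrate the statement.

\begin{itemize}
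  \item For $q=3$ and $r=2$, the sets of size $0$, $1$ and $2$ give the three conditions in the abstract.
  \item For $r=1$ and constant $p$, the hypotheses become those of the perfect matching theorem of Lenz and Mubayi~\cite{LM1}.
  \item Let $n$ and $p$ be as in the theorem, with $n\ge 2q^2p^{-C}$. Let $A\subseteq\mathbb Z_n$ have density $p$ and Gowers norm $\|1_A-p\|_{U^{r+1}}\le p^C/2$, and let $H$ consist of the $q$-sets with sum in $A$. To test a link against a $j$-layout, fix all but $j+1$ coordinates and apply the Gowers--Cauchy--Schwarz inequality. This verifies the hypothesis, so some $S(r,q,n)$ on $\mathbb Z_n$ has all of its block sums in $A$.
\end{itemize}

When $q=r+1$, the condition on $H$ itself can be exchanged for a larger density in the vertex links. The analogous statement for $r=1$ is the asymptotic form of Dirac's theorem for perfect matchings.

\begin{thm}\label{thm:half}
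Let $r\ge2$, $q=r+1$, $d>1/2$ and $p>0$. There are $\mu>0$ and $n_0$ with the following property. Let $H$ be a $q$-graph on an admissible number $n\ge n_0$ of vertices. Suppose that every vertex link is $(d,\mu,r-1)$-dense, and that $L_H(S)$ is $(p,\mu,r-|S|)$-dense whenever $2\le|S|\le r$. Then $H$ contains an $S(r,r+1,n)$.
\end{thm}

Both theorems are sharp. In Theorem~\ref{thm:main}, some condition on the $r$-sets is clearly necessary, and the order of the condition cannot be lowered at even one smaller set.

\begin{prop}\label{prop:constr}
Let $q>r>s\ge0$ and $\mu>0$. For all large $n$ there are a $q$-graph $H$ on $n$ vertices and an $s$-set $S_0$ such that
\begin{itemize}
  \item for every $S$ with $|S|\le r$ and every nonempty family $\cI$ of subsets of $[q-|S|]$, the link $L_H(S)$ is $(1/2,\mu,\cI)$-dense, unless $S\supseteq S_0$ and $\cI$ has order at least $r-s$,
  \item $H$ contains no $S(r,q,n)$.
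\end{itemize}
\end{prop}

Taking $s=0$ and $q=r+1$ shows that Theorem~\ref{thm:half} fails for $d=1/2$. We also obtain the promised classification.

\begin{cor}\label{cor:class}
Let $q>r\ge 2$, and for $0\le t\le r$ let $\cI_t$ be a nonempty family of subsets of $[q-t]$. The following are equivalent.
\begin{itemize}
  \item[(i)] For every $p>0$ there is $\mu>0$ such that, for large admissible $n$, an $n$-vertex $q$-graph contains an $S(r,q,n)$ whenever the link of each $t$-set is $(p,\mu,\cI_t)$-dense for all $t\le r$.
  \item[(ii)] For every $0\le s\le r$, some $\cI_t$ with $t\ge s$ has order at least $r-s$.
\end{itemize}
\end{cor}

Section~\ref{sec:absorb} reduces the existence of a Steiner system to two properties of $H$, and Section~\ref{sec:embed} contains an embedding lemma. We verify the two properties for Theorem~\ref{thm:main} in Section~\ref{sec:main} and for Theorem~\ref{thm:half} in Section~\ref{sec:half}. Proposition~\ref{prop:constr} and Corollary~\ref{cor:class} are proved in Section~\ref{sec:constr}.

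\section{Absorbing Trades}\label{sec:absorb}

Fix $q>r\ge2$ and put $h=\binom qr$. Unless stated otherwise, implicit constants depend only on $q$ and $r$, and $n$ is large. For $f:\binom Vr\to\mathbb R$ and a $q$-set $B$, write
\[ f(B)=\sum_{e\in\binom Br}f(e),\qquad \|f\|=\sum_e|f(e)|. \]
Inside an expectation or a probability, $e$ is a uniformly random $r$-set and $B$ is a uniformly random $q$-set. We write $x^+=\max\{x,0\}$ and $x^-=\max\{-x,0\}$.

\begin{definition}
A \emph{trade} is a pair $(\cA,\cB)$ of disjoint families of $q$-sets, called \emph{blocks}, which decompose the same $r$-graph. A \emph{rooted trade} $\cT$ is a trade with a distinguished block $Q\in\cA$. Its vertex set $V(\cT)$ is the union of its blocks, and we write $v=|V(\cT)|$.

A $q$-graph $H$ is \emph{$(\cT,\kappa)$-rich} if every injection $Q\to V$ extends to at least $\kappa n^{v-q}$ injections $V(\cT)\to V$ which map all blocks other than $Q$ to edges of $H$.
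\end{definition}

\begin{definition}
A $q$-graph $H$ is \emph{$\kappa$-spacious} if
\[ \E\big[1_H(B)f(B)^-\big]\ge\kappa\,\E|f(e)| \]
for every $f:\binom Vr\to\mathbb R$ with $\E f(e)\le0$.
\end{definition}

We will show that these two properties force a Steiner system. The argument uses the refined absorption method of Delcourt and Postle, including their device of attaching a gadget to each clique of an absorber. We quote two of their results. The first is the Refined Omni-Absorber Theorem, in the case of a complete host.

\begin{lemma}[\cite{DP}]\label{lem:omni}
There is $C_0=C_0(q,r)$ such that the following holds for large $n$. Let $n^{1-1/r}\log n\le\Delta\le n/C_0$, and let $X$ be an $r$-graph on $V$ with $\Delta(X)\le\Delta$. Then there are an $r$-graph $A_0$ on $V$, disjoint from $X$, and a family $\cF$ of $q$-sets such that
\begin{itemize}
  \item $\Delta(A_0)\le C_0\Delta$,
  \item $\binom Fr\subseteq X\cup A_0$ for all $F\in\cF$, and each $r$-set lies in at most $C_0$ members of $\cF$,
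  \item for every divisible $L\subseteq X$, some subfamily of $\cF$ decomposes $L\cup A_0$.
\end{itemize}
\end{lemma}

The second is the nibble with reserves from~\cite{DP22}, as stated in~\cite[Section 2.2]{DP}.

\begin{lemma}[\cite{DP22,DP}]\label{lem:nibble}
For $h\ge2$ and $0<\beta<1$ there is $0<\alpha<1$ such that the following holds for large $D$. Let $X$ and $Y$ be disjoint sets. Let $G_1$ be an $h$-graph on $Y$, and let $G_2$ be an $h$-graph on $X\cup Y$ whose edges have exactly one vertex in $Y$. Suppose that
\begin{itemize}
  \item any two vertices lie in at most $D^{1-\beta}$ edges of $G_1\cup G_2$,
  \item all degrees in $G_1$ lie between $D-D^{1-\beta}$ and $D$,
  \item in $G_2$, vertices of $X$ have degree at most $D$ and vertices of $Y$ have degree at least $D^{1-\alpha}$.
\end{itemize}
Then $G_1\cup G_2$ has a matching which covers $Y$.
\end{lemma}

We also need a simple count. If $Z$ is an $r$-graph with $\Delta(Z)\le\theta n$ and $e$ is an $r$-set, then
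\begin{equation}\label{eq:count}
  \text{at most $2^q\theta n^{q-r}$ sets of size $q$ contain both $e$ and a member of $Z\setminus\{e\}$.}
\end{equation}
Indeed, that member has a vertex $y\notin e$. There are at most $n^{q-r-1}$ choices for the $q$-set without $y$, then at most $2^q$ for the member without $y$, and then at most $\theta n$ for $y$.

\begin{lemma}\label{lem:frac}
There is $C_1=C_1(q,r)$ such that the following holds. Let $H$ be $\kappa$-spacious, and let $Z$ be an $r$-graph with $\Delta(Z)\le\kappa n/C_1$. Then there is $w:H\to[0,C_1\kappa^{-1}n^{r-q}]$ such that $\sum_{B\supseteq e}w(B)$ equals $1$ for every $r$-set $e\notin Z$ and $0$ for every $e\in Z$.
\end{lemma}

\begin{proof}
Let $H'$ consist of the edges of $H$ containing no member of $Z$, and let $\omega=C_1\kappa^{-1}n^{r-q}$. As $w$ ranges over $[0,\omega]^{H'}$, the vectors $(\sum_{B\supseteq e}w(B))_{e\notin Z}$ form a compact convex set. Suppose that it misses the all-ones vector. By separation there is a function $f$, zero on $Z$, such that $\sum_{B\in H'}w(B)f(B)>\sum_ef(e)$ for all such $w$.

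Taking $w=0$ gives $\sum_e f(e)<0$. Taking $w(B)=\omega$ if $f(B)<0$, and $w(B)=0$ otherwise, gives $\omega\sum_{B\in H'}f(B)^-<\|f\|$. But spaciousness and~\eqref{eq:count} give
\[ \sum_{B\in H'}f(B)^-\ \ge\ \kappa\frac{\binom nq}{\binom nr}\|f\|-\frac{2^q\kappa}{C_1}n^{q-r}\|f\|. \]
These inequalities are incompatible when $C_1$ is large.
\end{proof}

\begin{lemma}[Absorbing Lemma]\label{lem:absorb}
There is $a=a(q,r)\in(0,1)$ such that the following holds for every rooted trade $\cT$ and all sufficiently large admissible $n$. Every $n$-vertex $q$-graph $H$ which is $(\cT,n^{-a})$-rich and $n^{-a}$-spacious contains an $S(r,q,n)$.
\end{lemma}

\begin{proof}
In this proof implicit constants may depend on $\cT$. Take $\alpha$ from Lemma~\ref{lem:nibble} with $\beta=1/(4q)$, and set
\[ a=\frac{\alpha}{8h},\qquad \rho=n^{-4a},\qquad D_0=n^{q-r-2a}. \]
Lemma~\ref{lem:frac} applies whenever $\Delta(Z)\le n^{1-2a}$, and it gives weights of at most $1/D_0$. The case $Z=\emptyset$ shows that every $r$-set lies in at least $D_0$ edges of $H$.

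\medskip\textbf{Step 1: the reserve.} Put each $r$-set into $X$ independently with probability $\rho$. With high probability $\Delta(X)\le2\rho n$. We claim that also, with high probability,
\begin{equation}\label{eq:reserve}
 \text{each $r$-set $e$ lies in at least $\tfrac14\rho^{h-1}D_0$ edges $B\in H$ with $\tbinom Br\setminus\{e\}\subseteq X$.}
\end{equation}
To see this, greedily split $L_H(e)$ into at most $qn^{q-r-1}$ matchings. The matchings of size at least $n^{1-2a}/(2q)$ contain at least $D_0/2$ edges in total. Within one matching, the events $\binom Br\setminus\{e\}\subseteq X$ are independent and have probability $\rho^{h-1}$. Since $\rho^{h-1}n^{1-2a}\ge n^{1/2}$, Chernoff's inequality and a union bound show that all of these large matchings have at least half the expected number of successes. This proves~\eqref{eq:reserve}. Fix such an $X$.

\medskip\textbf{Step 2: the absorber.} Since $4a<1/r$, Lemma~\ref{lem:omni} applies with $\Delta=2\rho n$ and gives $A_0$ and $\cF$. Each $(r-1)$-set lies in $O(\rho n)$ members of $\cF$. Hence each $i$-set with $0\le i<r$ lies in $O(\rho n^{r-i})$ members of $\cF$.

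Let $\Gamma$ consist of the $r$-sets which lie in a block of $\cT$ but not in $Q$. We process the sets $F\in\cF$ in turn and maintain an $r$-graph $Z$, initially $X\cup A_0$. If $\Delta(Z)>n^{1-2a}$, we abort. Otherwise, fix a bijection $Q\to F$. Among its extensions provided by richness, choose one, $\phi_F$, uniformly at random subject to $\phi_F(\Gamma)\cap Z=\emptyset$. Then add $\phi_F(\Gamma)$ to $Z$. Each member of $\Gamma$ has a vertex outside $Q$, so only $O(n^{v-q-2a})$ extensions are excluded, and at least $\frac12n^{v-q-a}$ remain.

Fix an $(r-1)$-set $U$. If $|U\cap F|=i$, then $O(n^{v-q-(r-1-i)})$ extensions have $U$ inside their image. So, given any history, $U$ lies in the image of $\phi_F$ with probability $O(n^{a-(r-1-i)})$. These bounds sum over $F\in\cF$ to $O(\rho n^{1+a})=O(n^{1-3a})$. The number of steps at which this happens is stochastically dominated by a sum of independent Bernoulli variables with that mean. By Chernoff's inequality and a union bound over $U$, with high probability $\Delta(Z)=O(n^{1-3a})$ throughout, and we never abort.

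Fix such an outcome. Let $Z$ be the final $r$-graph and put $A=Z\setminus X$. Then
\begin{equation}\label{eq:absorber}
  \text{for every divisible $L\subseteq X$, some subfamily of $H$ decomposes $L\cup A$.}
\end{equation}
Indeed, let $\cF_L\subseteq\cF$ decompose $L\cup A_0$. For $F\in\cF_L$ take $\phi_F(\cB)$, which decomposes $\phi_F(\Gamma)\cup\binom Fr$. For $F\in\cF\setminus\cF_L$ take $\phi_F(\cA\setminus\{Q\})$, which decomposes $\phi_F(\Gamma)$. The case $L=\emptyset$ shows that $A$ is divisible.

\medskip\textbf{Step 3: covering the rest.} Let $Y=\binom Vr\setminus Z$, and let $w$ be given by Lemma~\ref{lem:frac} for $Z$. Form an $h$-graph $G_1$ on $Y$ by including $\binom Br$ with probability $D_0w(B)$, independently for each $B\in H$. All expected degrees equal $D_0$, so we may fix an outcome in which all degrees are $D_0\pm D_0^{2/3}$. Let $G_2$ consist of the sets $\binom Br$, with $B\in H$, which have one member in $Y$ and all others in $X$.

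We check Lemma~\ref{lem:nibble} with $D=D_0+D_0^{2/3}$. Two $r$-sets lie in at most $n^{q-r-1}\le D^{1-\beta}$ common $q$-sets, and the degrees in $G_1$ are as required. In $G_2$, members of $Y$ have degree at least $\frac14\rho^{h-1}D_0\ge D^{1-\alpha}$ by~\eqref{eq:reserve}, because $\rho^{h-1}=n^{4a-\alpha/2}$ and $D\ge n^{1/2}$. As $h\ge3$, every edge of $G_2$ has at least two members in $X$. So by~\eqref{eq:count}, members of $X$ have degree $O(\rho n^{q-r})\le D$.

We obtain a subfamily of $H$ which decomposes $Y\cup(X\setminus L)$ for some $L\subseteq X$. This $r$-graph is divisible, as are $A$ and $\binom Vr$, so $L$ is divisible. Now~\eqref{eq:absorber} completes the Steiner system.
\end{proof}

\section{Embedding Lemma}\label{sec:embed}

\begin{definition}
A $q$-graph $H$ is \emph{$(p,\mu)$-linked} if $L_H(S)$ is $(p,\mu,r-|S|)$-dense whenever $0\le |S|\le r$. It is \emph{weakly $(p,\mu)$-linked} if this holds whenever $1\le|S|\le r$. We always take $0<p\le 1$.
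\end{definition}

\begin{definition}
A trade rooted at $Q$ is \emph{adapted} if its other blocks have an ordering $B_1,\dots,B_m$ such that $|B_i\cap Q|\le r$ for all $i$, and
\[ |(B_i\cap B_j)\setminus Q|\le r-|B_i\cap Q|\qquad\text{for all } j<i. \]
\end{definition}

Adapted orderings and the edge-by-edge count below are due to Lenz and Mubayi~\cite{LM2}, in the case where each edge has at most one prescribed vertex. Here a block may have up to $r$ of them.

\begin{lemma}\label{lem:embed}
Let $\cT$ be an adapted trade with ordering $B_1,\dots,B_m$, and fix an injection $Q\to V$. Let $N_i$ be the number of maps $V(\cT)\to V$ which extend it and send each of $B_1,\dots,B_i$ onto an edge of $H$. If $H$ is $(p,\mu)$-linked, then
\[ N_i\ge(p^i-i\mu)n^{v-q}. \]
The same holds if $H$ is weakly $(p,\mu)$-linked and $B_1,\dots,B_i$ all meet $Q$.
\end{lemma}

\begin{proof}
We have $N_0=n^{v-q}$, so it suffices to prove that $N_i\ge pN_{i-1}-\mu n^{v-q}$. Let $S$ be the image of $B_i\cap Q$ and let $k=q-|S|$. Fix the images of all vertices outside $Q\cup B_i$, and let $x\in V^k$ list the images of the vertices of $B_i\setminus Q$.

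For $j<i$, the condition that $B_j$ is sent onto an edge involves at most $r-|S|$ coordinates of $x$. So the tuples $x$ counted by $N_{i-1}$ form $K(\Lambda)$ for an $(r-|S|)$-layout $\Lambda$. Such a tuple is counted by $N_i$ exactly when it spans an edge of $L_H(S)$. At least $p|K(\Lambda)|-\mu n^k$ of them do. Now sum over the $n^{v-q-k}$ choices of the fixed images.
\end{proof}

\section{Steiner systems in linked hypergraphs}\label{sec:main}

To prove Theorem~\ref{thm:main}, we check the two hypotheses of Lemma~\ref{lem:absorb}. Richness follows from Lemma~\ref{lem:embed} once we have an adapted trade. Spaciousness follows from a comparison of $H$ with the complete $q$-graph.

\subsection{Richness}

For $r=1$, the rows and columns of a $q\times q$ grid form an adapted trade. This is the absorber used in~\cite{LM2}. For larger $r$ we use polynomial trades and the operation of gluing trades along a block, as in Keevash's clique exchange construction~\cite{K3}. What we add is a recursive gluing rule which makes the outcome adapted.

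\begin{lemma}\label{lem:trade}
For all $q>r\ge2$ there is an adapted trade.
\end{lemma}

\begin{proof}
Take a prime $\pi\ge q$, and identify a polynomial $P$ over $\mathbb F_\pi$ with the $q$-set $\{(i,P(i)):i\in[q]\}$. Consider the polynomials of degree less than $r$, and the monic polynomials of degree $r$. By interpolation, each of these two families decomposes the $r$-graph of all $r$-subsets of $[q]\times\mathbb F_\pi$ with distinct first coordinates. Call this the \emph{basic trade}. Any two of its blocks share at most $r$ vertices.

Given a trade $(\cA,\cB)$ and a block $B$, say $B\in\cA$, we \emph{glue along $B$} as follows. Take a copy $(\cA',\cB')$ of the basic trade with $B\in\cB'$, in which all vertices outside $B$ are new. The two underlying $r$-graphs intersect exactly in $\binom Br$, so
\[ \big((\cA\setminus\{B\})\cup\cA',\ \cB\cup(\cB'\setminus\{B\})\big) \]
is a trade. The case $B\in\cB$ is symmetric. The operation deletes $B$, keeps all other blocks, and creates a bounded number of new ones.

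Start with the basic trade, choose a root $Q$, and call all other blocks \emph{pending}. While there is a pending block $B$, glue along it. Append the new blocks which contain $B\cap Q$ to a list, and call the other new blocks pending. Every new block meets $Q$ in a subset of $B\cap Q$, and for the pending ones this subset is proper. So the process ends. At the end every block other than $Q$ is on the list and meets $Q$ in at most $r$ vertices.

We claim that the list is an adapted ordering. Suppose that $B_i$ was created by gluing along $B$, put $S=B\cap Q=B_i\cap Q$, and let $j<i$. If $B_j$ was created in the same step, then $B_i\cap B_j$ contains $S$ and has at most $r$ elements. If it was created earlier, then $B_i\cap B_j\subseteq B_i\cap B$, and $B_i\cap B$ contains $S$ and has at most $r$ elements. In both cases $|(B_i\cap B_j)\setminus Q|\le r-|S|$.
\end{proof}

\subsection{Spaciousness}

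A function $f$ may be concentrated on very few $r$-sets, and then an error of $\mu n^q$ tells us nothing. The next lemma uses the links to obtain an error proportional to the size of the support. Put $b=3^r+h+1$.

\begin{lemma}\label{lem:relative}
Let $0<\delta<1$ and $\mu\le\delta^b$. Color $\binom Vr$ from a set of at most $1/\delta$ colors which includes the color $0$, and let $W$ consist of the $r$-sets of nonzero color. Let $g:\binom Vq\to[0,1]$ be such that $g(B)$ depends only on the multiset of colors on $\binom Br$, and vanishes when these colors are all $0$. If $H$ is $(p,\mu)$-linked, then
\[ \sum_{B\in H}g(B)\ \ge\ p\sum_{B\in\binom Vq}g(B)-O(\delta|W|n^{q-r}). \]
The same holds if $H$ is weakly $(p,\mu)$-linked and $|W|<\delta^bn^r$.
\end{lemma}

\begin{proof}
For $0\le s\le r$ let $\epsilon_s=\delta^{3^{r-s}}$. Then $\epsilon_t\le\delta\epsilon_s\epsilon_{s'}$ whenever $t<\min\{s,s'\}$. Call an $s$-set $S$ \emph{heavy} if $d_W(S)\ge\epsilon_sn^{r-s}$, and a \emph{core} if it is heavy but has no heavy proper subset. Every member of $W$ is heavy, and so contains a core. In the weak case, $\emptyset$ is not a core.

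By double counting, any set $T$ lies in at most $2^rd_W(T)/(\epsilon_sn^{r-s})$ heavy $s$-sets. Taking $T=\emptyset$ gives
\begin{equation}\label{eq:cores}
  \sum_{S\text{ core}}\epsilon_{|S|}n^{q-|S|}=O(|W|n^{q-r}).
\end{equation}

Fix a core $S$ of size $s$. We claim that only $O(\delta\epsilon_sn^{q-s})$ of the $q$-sets containing $S$ contain another core $S'$. The set $T=S\cap S'$ is a proper subset of both cores, so it is not heavy. Given $T$, of size $t$, and given $s'=|S'|$, the number of choices for $S'$ is therefore at most
\[ 2^r\epsilon_tn^{s'-t}/\epsilon_{s'}\le2^r\delta\epsilon_sn^{s'-t}. \]
At most $n^{q-s-(s'-t)}$ sets of size $q$ contain $S\cup S'$, and the claim follows.

Regard $g$ as a function of the multiset of colors, with value $0$ on multisets which do not occur. For a core $S\subseteq B$, let $g_S(B)$ be the value of $g$ after every $r$-subset of $B$ not containing $S$ is recolored $0$. If $B$ contains no core, then $g(B)=0$. If $S$ is the only core in $B$, then every member of $W$ inside $B$ contains $S$, so $g(B)=g_S(B)$. The claim and~\eqref{eq:cores} now give
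\begin{equation}\label{eq:split}
  \sum_B\Big|g(B)-\sum_{S\subseteq B\text{ core}}g_S(B)\Big|=O(\delta|W|n^{q-r}).
\end{equation}

Again fix a core $S$ of size $s$. Partition the tuples $x\in V^{q-s}$ according to the colors of the sets $S\cup\{x_i:i\in I\}$ with $I\in\binom{[q-s]}{r-s}$, using an extra color for sets with fewer than $r$ elements. There are at most $(2/\delta)^h$ classes, and each is $K(\Lambda)$ for an $(r-s)$-layout $\Lambda$. The value of $g_S$ is the same for all tuples in one class which extend $S$ to a $q$-set. Applying the density of $L_H(S)$ to each class gives
\[ \sum_{S\subseteq B\in H}g_S(B)\ \ge\ p\sum_{B\supseteq S}g_S(B)-(2/\delta)^h\mu n^{q-s}. \]
By~\eqref{eq:cores}, the error terms sum over all cores to $O(\delta^{-h}\epsilon_0^{-1}\mu|W|n^{q-r})=O(\delta|W|n^{q-r})$. Together with~\eqref{eq:split}, this proves the lemma.
\end{proof}

Applying this at every dyadic scale handles arbitrary real functions.

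\begin{lemma}\label{lem:negative}
Let $1/\epsilon$ be a positive even integer, let $\mu\le\epsilon^{2b}$, and let $f:\binom Vr\to\mathbb R$. If $H$ is $(p,\mu)$-linked, then
\[ \E\big[1_H(B)f(B)^-\big]\ \ge\ p\,\E\big[f(B)^-\big]-O(\epsilon)\,\E|f(e)|. \]
The same holds if $H$ is weakly $(p,\mu)$-linked and $f$ is nonzero on fewer than $\epsilon^{2b}n^r$ sets.
\end{lemma}

\begin{proof}
Let $M$ range over $\{2^i:i\in\mathbb Z\}$. If $|f(e)|\ge M$, put $f_M(e)=\infty$. Otherwise let $f_M(e)$ be $f(e)$ rounded towards zero to a multiple of $\epsilon M$. This is a coloring with at most $2/\epsilon\le\epsilon^{-2}$ colors, and the sets of nonzero color form $W_M=\{e:|f(e)|\ge\epsilon M\}$.

Say that $B$ has \emph{scale $M$} if $M/2\le\max_{e\subseteq B}|f(e)|<M$. Since $1/\epsilon$ is even, this can be read from the values of $f_M$ on $\binom Br$. Let $g_M(B)=f_M(B)^-$ if $B$ has scale $M$, and $g_M(B)=0$ otherwise. Lemma~\ref{lem:relative}, applied to $g_M/(hM)$ with $\delta=\epsilon^2$, gives
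\[ \sum_{B\in H}g_M(B)\ \ge\ p\sum_Bg_M(B)-O(\epsilon^2M|W_M|n^{q-r}). \]
A geometric series shows that $\sum_MM|W_M|\le2\|f\|/\epsilon$. So these errors sum to $O(\epsilon\|f\|n^{q-r})$.

Each $B$ on which $f$ does not vanish identically has exactly one scale. Hence, for every $B$,
\[ \Big|f(B)^--\sum_Mg_M(B)\Big|\le2h\epsilon\sum_{e\subseteq B}|f(e)|. \]
These errors also sum to $O(\epsilon\|f\|n^{q-r})$. Dividing by $\binom nq$ finishes the proof.
\end{proof}

It remains to treat the complete $q$-graph.

\begin{lemma}\label{lem:complete}
There is $\gamma=\gamma(q,r)>0$ such that $\E[f(B)^-]\ge\gamma\,\E|f(e)|$ whenever $n\ge q+r$ and $\E f(e)\le0$.
\end{lemma}

\begin{proof}
By Gottlieb's theorem~\cite{Got}, the inclusion matrix between the $r$-subsets and the $q$-subsets of a $(q+r)$-set $U$ is invertible over $\mathbb R$. Thus $\sum_{e\subseteq U}|f(e)|=O(\sum_{B\subseteq U}|f(B)|)$. Averaging over $U$ gives $\E|f(e)|=O(\E|f(B)|)$. Finally,
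\[ \E|f(B)|=h\,\E f(e)+2\,\E[f(B)^-]\le2\,\E[f(B)^-]. \qedhere \]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cT$ be the trade from Lemma~\ref{lem:trade}, with $m$ blocks besides the root. Take $a$ from Lemma~\ref{lem:absorb}, put $c=a/(2m)$, and let $C$ be large in terms of $q$ and $r$.

Only $O(n^{v-q-1})$ of the maps counted in Lemma~\ref{lem:embed} fail to be injective, and
\[ p^m-mp^C-O(1/n)\ge p^m/2\ge n^{-a}. \]
So $H$ is $(\cT,n^{-a})$-rich.

Choose $\epsilon=\Theta(p)$, with $1/\epsilon$ an even integer, so that the factor $O(\epsilon)$ in Lemma~\ref{lem:negative} is at most $\gamma p/2$. Since $p\le1/2$ and $C$ is large, $p^C\le\epsilon^{2b}$. By Lemmas~\ref{lem:negative} and~\ref{lem:complete}, $H$ is $(\gamma p/2)$-spacious, and $\gamma p/2\ge n^{-a}$. Lemma~\ref{lem:absorb} now gives the Steiner system.
\end{proof}

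\section{Vertex links of density above one half}\label{sec:half}

In this section $q=h=r+1\ge3$. Without a condition on $H$ itself, Lemma~\ref{lem:negative} still handles functions of small support. We complement it with a lemma for bounded functions, and then split a general function into two such parts.

\subsection{Bounded functions}

The proof uses an energy increment of the kind that gives the weak regularity lemma of Frieze and Kannan~\cite{FK}.

\begin{lemma}\label{lem:bounded}
Let $d>1/2$ and let $1/\eta\ge2$ be an integer. There are $\kappa,\mu>0$ such that the following holds for large $n$. If every vertex link of $H$ is $(d,\mu,r-1)$-dense, and $f:\binom Vr\to[-1,1]$ satisfies $\E[1_H(B)f(B)^-]\le\kappa$, then
\[ \E[f(B)^-]\le6\,\E f(e)+O(\eta). \]
\end{lemma}

\begin{proof}
Round $f$ up to multiples of $\eta$. This preserves the hypothesis and changes both sides of the conclusion by $O(\eta)$. Now $f$ takes values in a set of size at most $3/\eta$, and
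\begin{equation}\label{eq:few}
  \Prb\big(B\in H\text{ and }f(B)<0\big)\le\kappa/\eta.
\end{equation}
View $f$ as a function on $V^r$ which is zero on tuples with a repeated entry. Give $V^r$ the uniform measure. Let $y$ be uniform in $V^{r+1}$, and let $y^i\in V^r$ be $y$ with its $i$th entry deleted. Tuples with repeated entries affect the conclusion by only $O(1/n)$.

Call a partition $\cP$ of $V^r$ \emph{cylindrical} if each class is $K(\Lambda)$ for an $(r-1)$-layout $\Lambda$. Its \emph{energy} is $\sum_\nu\|\Prb(f=\nu\mid\cP)\|_2^2\le1$, where $\nu$ ranges over the values of $f$. Let $\xi>0$ be small in terms of $\eta$ and $d$. Start with the trivial partition. As long as the current partition $\cP$ has a cylindrical refinement with at most $|\cP|^{r+1}(3/\eta)^r$ classes whose energy is larger by more than $\xi^2$, pass to that refinement. We stop within $\xi^{-2}$ steps, at a partition $\cP$ whose size is bounded in terms of $r$, $\eta$ and $\xi$.

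Fix $i$ and the value of $y_i$. Partition the possible tuples $y^i$ according to their $\cP$-class, together with the $\cP$-classes and $f$-values of all $y^j$ with $j\ne i$. Each such $y^j$ involves only $r-1$ entries of $y^i$. So this partition $\cP_{i,y_i}$ is a cylindrical refinement of $\cP$ with at most $|\cP|^{r+1}(3/\eta)^r$ classes. By the choice of $\cP$ and the Pythagorean theorem,
\begin{equation}\label{eq:energy}
 \big\|\Prb(f=\nu\mid\cP_{i,y_i})-\Prb(f=\nu\mid\cP)\big\|_2\le\xi\qquad\text{for every }\nu.
\end{equation}

Suppose that $\psi(y)\in\{0,1\}$ is determined by the $\cP$-classes of $y^1,\dots,y^{r+1}$. Suppose also that $g_1,\dots,g_{r+1}:V^r\to[0,1/\eta]$ are each determined by the $\cP$-class and the $f$-value. Writing $\bar g_i=\E(g_i\mid\cP)$, we have
\begin{equation}\label{eq:counting}
  \E\Big[\psi(y)\prod_ig_i(y^i)\Big]=\E\Big[\psi(y)\prod_i\bar g_i(y^i)\Big]+O_\eta(\xi).
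\end{equation}
Indeed, replace the $g_i$ by the $\bar g_i$ one at a time. Once $y_i$ is fixed, the product of the other factors is bounded by $\eta^{-r}$ and is constant on the classes of $\cP_{i,y_i}$. So~\eqref{eq:energy} bounds each change by $O_\eta(\xi)$.

On each class of $\cP$, let $\ell$ be the least value with $\Prb(f\le\ell\mid\cP)\ge\eta$, and let $u$ be the greatest value with $\Prb(f\ge u\mid\cP)\ge1/2$. Then $\Prb(f<\ell\mid\cP)<\eta$, $\Prb(f>u\mid\cP)<1/2$, and $\ell\le u$. Define
\[ g=\frac{1_{\{f\le\ell\}}}{\Prb(f\le\ell\mid\cP)},\qquad
   \psi(y)=1_{\{\ell(y^1)+\dots+\ell(y^r)+u(y^{r+1})<0\}},\qquad
   \Phi(y)=\psi(y)\prod_{i\le r}g(y^i). \]
We claim that $\E\psi\le\eta$. Since $\bar g=1$, \eqref{eq:counting} gives
\[ \E\Phi=\E\psi+O_\eta(\xi)\qquad\text{and}\qquad
   \E\big[\Phi\cdot1_{\{f(y^{r+1})>u(y^{r+1})\}}\big]\le\tfrac12\E\psi+O_\eta(\xi). \]
For fixed $y_{r+1}$, the function $\Phi$ is constant on the classes of $\cP_{r+1,y_{r+1}}$. Applying the density of the link of $y_{r+1}$ to each class gives
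\[ \E\big[\Phi\cdot1_H(\{y_1,\dots,y_{r+1}\})\big]\ge d\,\E\Phi-O_{\eta,\xi}(\mu). \]
If $\Phi(y)>0$, $f(y^{r+1})\le u(y^{r+1})$, and $y$ spans an edge $B$, then $f(B)<0$. So by~\eqref{eq:few},
\[ (d-\tfrac12)\,\E\psi\le O_\eta(\xi)+O_{\eta,\xi}(\mu)+\eta^{-r-1}\kappa. \]
Choosing first $\xi$, and then $\mu$ and $\kappa$, small enough proves the claim.

Put $t(y)=-\sum_{i\le r+1}\ell(y^i)$. Whenever $\psi(y)=0$ we have $(u-\ell)(y^{r+1})\ge t(y)^+$. Therefore
\[ \E(f-\ell)\ge\tfrac12\E(u-\ell)-O(\eta)\ge\tfrac12\E[t^+]-O(\eta). \]
Also $\E\ell=-\E t/(r+1)\ge-\frac13\E[t^+]$. Adding these gives $\E[t^+]\le6\,\E f+O(\eta)$. Finally, $\sum_if(y^i)=\sum_i(f-\ell)(y^i)-t(y)$ and $\E[(f-\ell)^-]\le2\eta$. Hence $\E[f(B)^-]\le\E[t^+]+O(\eta)$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:half}}

The absorbers below come from the intersection of two vertex links. Zhang and Ge~\cite{ZG} also use such intersections to absorb a triple, under a codegree condition.

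\begin{proof}[Proof of Theorem~\ref{thm:half}]
We may assume that $p\le1/2$, so that $H$ is weakly $(p,\mu)$-linked. By Lemma~\ref{lem:absorb}, it suffices to show that $H$ is rich and spacious with positive constants independent of $n$.

\medskip\textbf{Richness.} Take vertices $x_1,\dots,x_q,x_1',\dots,x_q'$, and for $I\subseteq[q]$ let
\[ B_I=\{x_i:i\in I\}\cup\{x_i':i\notin I\}. \]
An $r$-subset of a block lies in exactly two blocks, and their index sets have sizes of opposite parity. So the two parity classes form a trade $\cT$, which we root at $Q=B_{[q]}$. List the other $m=2^q-1$ blocks by nonincreasing $|I|$, ending with $B_{\{1\}}$ and $B_\emptyset$. If $B_J$ precedes $B_I$, then $J\not\subseteq I$, so $|(B_I\cap B_J)\setminus Q|=q-|I\cup J|\le r-|I|$. Thus $\cT$ is adapted. For any injection of $Q$, Lemma~\ref{lem:embed} gives $N_{m-2}\ge(p^{m-2}-m\mu)n^q$.

Now fix the image of $x_1'$, and let $z\in V^r$ list the images of $x_2',\dots,x_q'$. Each of the first $m-2$ blocks misses one of these $r$ vertices. So the tuples $z$ counted by $N_{m-2}$ form $K(\Lambda)$ for an $(r-1)$-layout $\Lambda$. The last two blocks require $z$ to span an edge in the links of the images of both $x_1$ and $x_1'$. Each link contains at least $d|K(\Lambda)|-\mu n^r$ of these tuples, so both contain at least $(2d-1)|K(\Lambda)|-2\mu n^r$. Hence $N_m\ge(2d-1)N_{m-2}-2\mu n^q$. After discarding the maps which are not injective, we see that $H$ is $(\cT,(d-\frac12)p^m)$-rich for small $\mu$ and large $n$.

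\medskip\textbf{Spaciousness.} Choose $\epsilon$ small in terms of $p$ and $r$, with $1/\epsilon$ an even integer, and put $R^*=2^{2/\epsilon}\epsilon^{-2b}$. Choose $\eta\le\epsilon/R^*$ with $1/\eta$ an integer. Let $\kappa\le\epsilon$ and $\mu\le\epsilon^{2b}$ be small enough for Lemma~\ref{lem:bounded}. Suppose that $H$ is not $\kappa$-spacious. Then some $f$ satisfies
\[ \E|f(e)|=1,\qquad\E f(e)\le0,\qquad\E[1_H(B)f(B)^-]<\kappa. \]
The quantities $R\,\Prb(|f(e)|>R)$, for $R=2^i\epsilon^{-2b}$ with $0\le i<2/\epsilon$, have sum at most $2$. Fix such an $R$ with $R\,\Prb(|f(e)|>R)\le\epsilon$, and define
\[ f_1=\min\{\max\{f,-R\},hR\},\qquad f_2=f\cdot1_{\{|f|>R\}}. \]
The function $f-f_1-f_2$ vanishes where $|f|\le R$ and is bounded by $hR$. Thus
\begin{equation}\label{eq:parts}
  \E|f(e)-f_1(e)-f_2(e)|\le h\epsilon.
\end{equation}

If $f(e)>hR$ for some $e\subseteq B$, then $f_1(B)>0$. Otherwise $f_1(B)\ge f(B)$. So $f_1(B)^-\le f(B)^-$ for every $B$. Lemma~\ref{lem:bounded}, applied to $f_1/(hR^*)$, gives
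\begin{equation}\label{eq:fone}
  \E[f_1(B)^-]\le6\,\E f_1(e)+O(\epsilon).
\end{equation}

Next, $|f(B)-f_2(B)|\le hR$ for every $B$. Moreover $f_2(B)=0$ unless some $e\subseteq B$ has $|f(e)|>R$, and this has probability at most $h\epsilon/R$. Hence $\E[1_H(B)f_2(B)^-]\le\kappa+h^2\epsilon$. By Markov's inequality, $f_2$ is nonzero on fewer than $\epsilon^{2b}n^r$ sets. So Lemma~\ref{lem:negative} gives
\begin{equation}\label{eq:ftwo}
  \E[f_2(B)^-]=O(\epsilon/p).
\end{equation}

In particular $\E f_2(e)=\E f_2(B)/h\ge-O(\epsilon/p)$. Since $\E f(e)\le0$, \eqref{eq:parts} then gives $\E f_1(e)\le O(\epsilon/p)$. Combining \eqref{eq:parts}, \eqref{eq:fone} and~\eqref{eq:ftwo}, we get
\[ \E[f(B)^-]\le\E[f_1(B)^-]+\E[f_2(B)^-]+h^2\epsilon=O(\epsilon/p). \]
For small $\epsilon$ this contradicts Lemma~\ref{lem:complete}.
\end{proof}

\section{Constructions}\label{sec:constr}

Lenz and Mubayi~\cite{LM2} used sums of random colors, placed either on the whole hypergraph or in one link, to exclude clique packings. We use a parity version of that construction, in which the obstruction is the product of all the signs.

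\begin{constr}
Fix an $s$-set $S_0\subseteq V$, and choose $\sigma:\binom{V\setminus S_0}{r-s}\to\{-1,1\}$ uniformly at random. The \emph{sign} of a $q$-set $B\supseteq S_0$ is the product of $\sigma(T)$ over all $(r-s)$-subsets $T$ of $B\setminus S_0$. Let $H$ consist of all $q$-sets which do not contain $S_0$, and all those which contain $S_0$ and have sign $1$.
\end{constr}

\begin{lemma}\label{lem:nodesign}
With probability at least $1/2$, $H$ contains no $S(r,q,n)$.
\end{lemma}

\begin{proof}
In a Steiner system, each set $S_0\cup T$ with $T\in\binom{V\setminus S_0}{r-s}$ lies in exactly one block. So if $H$ contains one, then $\prod_T\sigma(T)$ is the product of the signs of its blocks through $S_0$, which is $1$. But $\prod_T\sigma(T)=-1$ with probability $1/2$.
\end{proof}

\begin{lemma}\label{lem:constrdense}
With probability $1-o(1)$, $H$ has the density property in Proposition~\ref{prop:constr}.
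\end{lemma}

\begin{proof}
Let $|S|\le r$ and $k=q-|S|$. If $S\not\supseteq S_0$, then all but $O(n^{k-1})$ tuples span edges of $L_H(S)$, and there is nothing to prove. So suppose that $S\supseteq S_0$, and put $j=\min\{r-s,k\}\ge1$.

For a $j$-set $U\subseteq V\setminus S$, let $\sigma_S(U)$ be the product of $\sigma(T)$ over all $(r-s)$-sets $T$ with $U\subseteq T\subseteq U\cup(S\setminus S_0)$. There is at least one such $T$, because $j\ge r-|S|$. Different sets $U$ use different sets $T$. So the $\sigma_S(U)$ are independent uniform signs. View $\sigma_S$ as a function on $V^j$ which is zero on tuples that do not list a $j$-subset of $V\setminus S$. By Hoeffding's inequality, a fixed $(j-1)$-layout $\Lambda'$ on $V^j$ satisfies
\begin{equation}\label{eq:disc}
  \Big|\sum_{z\in K(\Lambda')}\sigma_S(z)\Big|\le2^{-r}\mu n^j
\end{equation}
with probability $1-\exp(-\Omega(\mu^2n^j))$. There are at most $2^{jn^{j-1}}$ such layouts and $O(n^r)$ sets $S$. So with probability $1-o(1)$, \eqref{eq:disc} holds for all $S$ and $\Lambda'$.

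Suppose that $\cI$ does not have order at least $r-s$. Then some $j$-set $J\subseteq[k]$ lies in no member of $\cI$. Let $\Lambda$ be an $\cI$-layout. We sum the signs of the sets $S\cup\{x_1,\dots,x_k\}$ over those $x\in K(\Lambda)$ for which this is a $q$-set.

Fix the entries of $x$ outside $J$, and write $z$ for the others. The condition $x\in K(\Lambda)$ defines a $(j-1)$-layout in $z$. The sign is $\sigma_S(z)$ times a product of $j$ functions with values $\pm1$, each depending on at most $j-1$ entries of $z$. Split the sum according to the values of these functions, and apply~\eqref{eq:disc} to each of the $2^j$ parts. This bounds the sum over $z$ by $\mu n^j+O(n^{j-1})$ in absolute value. So the total is at most $\mu n^k+O(n^{k-1})$ in absolute value.

It follows that at least $\frac12|K(\Lambda)|-\frac12\mu n^k-O(n^{k-1})$ tuples of $K(\Lambda)$ span edges of $L_H(S)$, as required.
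\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:constr}]
For large $n$, the conclusions of Lemmas~\ref{lem:nodesign} and~\ref{lem:constrdense} hold together with positive probability.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
Suppose that (ii) fails for some $s$. Then $s<r$, since every nonempty family has order at least $0$. Proposition~\ref{prop:constr} with this $s$ shows that (i) fails for $p=1/2$.

Now suppose that (ii) holds, and let $H$ satisfy the density conditions in (i). We may assume that $p\le1/2$. Let $S$ be an $s$-set with $s\le r$, and take $t\ge s$ such that $\cI_t$ has order at least $r-s$. Given an $(r-s)$-layout on $V^{q-s}$, fix the first $t-s$ coordinates. For all but a fraction $q^2/n$ of the choices, they extend $S$ to a $t$-set $S'$. The conditions on the other coordinates form an $\cI_t$-layout, to which we apply the density of $L_H(S')$. Summing over the choices shows that $L_H(S)$ is $(p,\mu+q^2/n,r-s)$-dense. So Theorem~\ref{thm:main} applies when $\mu=p^C/2$ and $n$ is large.
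\end{proof}

\end{document}
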